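\documentclass{article}

\usepackage{hyperref}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\def\E{{\bf E}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}

\title{\Large The flow relaxation of group Steiner tree:\\ Tree embeddings are not tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the natural flow relaxation of group Steiner tree has integrality gap $O(\log n \cdot \sqrt{\log \min\{n,k\}} \cdot \log k)$ on every undirected graph with $n$ vertices and $k$ groups. For $k$ polynomial in $n$ this is $O(\log^{5/2} n)$, so the bound of $O(\log^3 n)$ that comes from tree embeddings is not tight. As a consequence, group Steiner trees can be packed fractionally to within the same factor of the smallest cut between the root and a group. The proof uses a short random walk whose position, conditioned on its earlier positions, has a slowly varying density. We construct such a walk in every finite metric space, and we show that its guarantee is optimal already on a path.
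\end{abstract}

\section{Introduction}

We study the standard linear programming relaxation of the group Steiner tree problem. An instance consists of an undirected graph on $n$ vertices with nonnegative edge costs, a root $r$, and $k$ sets of vertices $S_1,\ldots,S_k$ called {\em groups}. We seek the cheapest tree that contains $r$ and at least one vertex of every group. In the {\em flow relaxation}, one buys fractional capacities on the edges so that each group, separately, can receive a unit of flow from the root. Our question is how much cheaper this can be than buying a tree.

The problem was introduced by Reich and Widmayer \cite{RW89}, and it contains both Steiner tree and set cover. Garg, Konjevod and Ravi \cite{GKR00} showed how to round the flow relaxation when the graph is a tree, at a loss of $O(\log N \log k)$, where $N$ is the size of the largest group. General graphs are reduced to trees by a probabilistic embedding \cite{Bar96,FRT04}, which costs another factor of $O(\log n)$. This bounds the integrality gap by $O(\log^2 n \log k)$, and a variant gives $O(\log n \log^2 k)$ \cite{CCGG98,FRT04}.

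Neither step can be improved much in isolation. Embeddings into trees need distortion $\Omega(\log n)$ \cite{Bar96}. Halperin, Kortsarz, Krauthgamer, Srinivasan and Wang \cite{HKKSW07} constructed trees on which the gap is $\Omega(\log^2 k)$, or $\Omega(\log^2 n/(\log\log n)^2)$ in terms of $n$. What these results leave open is whether the two losses multiply, that is, whether the gap on general graphs is as large as $\log^3 n$.

The corresponding question about approximation algorithms has been answered. The problem is hard to approximate within $\log^{2-\epsilon} k$ unless NP has quasi-polynomial Las Vegas algorithms \cite{HK03}, and Chekuri and P\'al \cite{CP05} gave an $O(\log^2 k)$-approximation in quasi-polynomial time. Very recent work removes the embedding loss in polynomial time \cite{arXiv26a,arXiv26b,BN26}; in particular, Belgi and Nutov \cite{BN26} obtain the ratio $O(\log\min\{n,k\}\log k)$. These guarantees are stated relative to the optimal tree, and such a guarantee does not bound the integrality gap. To our knowledge, the bounds from tree embeddings are still the best ones known for the relaxation.

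\paragraph{Our results.}
Let $T=\min\{n,k\}$. We show the following.
\begin{itemize}
\item The integrality gap of the flow relaxation is $O(\log n \sqrt{\log T} \log k)$ on all undirected graphs. This improves the better of the two bounds $O(\log^2 n\log k)$ and $O(\log n\log^2 k)$ by a factor of $\sqrt{\log T}$. In particular, the two losses above do not multiply (Section~\ref{sec:rounding}).

\item Every finite metric space carries a random walk with prescribed marginals that has small expected length and forgets its past quickly, in a sense made precise in Theorem~\ref{thm:walk}. The tradeoff between these two properties is optimal up to a constant factor (Section~\ref{sec:walks}).

\item If every cut separating the root from a group has capacity at least $\kappa$, then there is a fractional packing of group Steiner trees of value $\kappa/O(\log n\sqrt{\log T}\log k)$. If the trees are allowed to miss groups, every group can be served at rate $\kappa/O(\log n\sqrt{\log T})$ (Section~\ref{sec:packing}).
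\end{itemize}

We do not determine the exact order of the gap, since we prove no lower bound beyond that of \cite{HKKSW07}. Our proof is existential: it uses convex programs of exponential size. Also, for very small groups, with $\log N \ll \sqrt{\log T}$, the bound $O(\log n\log N\log k)$ remains the better one.

\paragraph{Our techniques.}
Like \cite{GKR00}, we sample a connected subgraph and bound the second moment of the number of times it meets a group. Our subgraph is traced by a walk $X_1,\ldots,X_T$. The second moment is large if a visit to a group makes later visits likely. The flow constraints rule this out as long as the conditional density of $X_t$, given $X_1,\ldots,X_s$, changes slowly along the edges.

We choose each step of the walk to minimize its expected length plus the sum of the mutual informations between the new position and {\em all} prefixes of the walk. A step is thus an optimal transport problem with an entropic penalty (see \cite{Leo14}), and iterating such steps is in the spirit of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO98}. The information terms telescope and pay for the length of the walk. This replaces the telescoping of logarithms of volumes in \cite{FRT04}.

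The improvement comes from the fact that the prefixes are nested. The conditional densities then form martingales, and the contributions of the $\log T$ time scales are orthogonal. We therefore lose $\sqrt{\log T}$ where adding up the scales would lose $\log T$. A similar saving from combining scales in $\ell_2$ is familiar in metric embeddings \cite{Rao99,KLMN05}.

\section{Rounding the flow relaxation}
\label{sec:rounding}

\paragraph{Group Steiner tree.}
Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices, edge costs $c_e\ge0$, root $r$, and nonempty groups $S_1,\ldots,S_k\subseteq V$. A {\em rooted tree} is a subtree of $G$ that contains $r$. It {\em hits} a group if it contains one of its vertices, and it is a {\em group Steiner tree} if it hits every group. We write $c(F)$ for the cost of a tree $F$, and $d$ for the shortest-path distance.

\paragraph{The flow relaxation.}
Let $\delta(U)$ be the set of edges with exactly one endpoint in $U$. By the max-flow min-cut theorem, the relaxation can be written as
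\begin{equation}
\label{eq:lp}
\begin{split}
&\min \sum_{e\in E} c_e x_e:\\
&\sum_{e\in\delta(U)} x_e\ge 1 \quad \text{for all $i$ and all $U$ with } S_i\subseteq U\subseteq V\setminus\{r\};\\
&x_e\ge0 \quad \text{for all } e\in E.
\end{split}
\end{equation}

\paragraph{Conditional densities.}
Let $\pi$ be a probability distribution on $V$ with full support, and let $X_1,\ldots,X_T$ be random vertices, each distributed according to $\pi$. We call this sequence a {\em walk}; its consecutive vertices need not be adjacent. Write $X_{\le s}=(X_1,\ldots,X_s)$, and for $1\le s<t\le T$ let
$$ p_{s,t}(v)=\frac{\Pr[X_t=v\mid X_{\le s}]}{\pi(v)}. $$
This is a random function on $V$, determined by $X_{\le s}$. It satisfies $\E[p_{s,t}(v)]=1$ for every $v$.

\medskip

Let $H_j=1+\frac12+\cdots+\frac1j$, with $H_0=0$. Throughout this section and Section~\ref{sec:packing}, we put
$$ T=\min\{n,k\}, \qquad \beta=4+8\sqrt{H_T}\,\ln n. $$

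\begin{theorem}
\label{thm:gap}
For every feasible solution $x$ of (\ref{eq:lp}), there is a group Steiner tree of cost at most $3\beta H_k\sum_e c_ex_e$.
\end{theorem}

The proof rests on the next theorem, which does not refer to groups or flows. We prove it in Section~\ref{sec:walks}. Distinct points are allowed to be at distance zero.

\begin{theorem}
\label{thm:walk}
Let $(V,d)$ be a metric space with $n$ points, and let $\pi$ be a distribution on $V$ with full support. For every integer $T\ge1$ and every $\lambda>0$, there is a walk $X_1,\ldots,X_T$ with marginals $\pi$ such that
\begin{equation}
\label{eq:length}
\sum_{t=2}^T \E[d(X_{t-1},X_t)]\le \frac{T\ln n}{\lambda},
\end{equation}
and, for all $t\le T$ and all $u,v\in V$,
\begin{equation}
\label{eq:smooth}
\sum_{s=1}^{t-1}\E\,|p_{s,t}(u)-p_{s,t}(v)|\le 2\lambda\sqrt{H_T}\,d(u,v).
\end{equation}
\end{theorem}

\paragraph{Our approach.}
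We take $\pi$ to be, essentially, the distribution of the vertex at which the flow of a random group ends. We choose $\lambda$ so that the expected length of the walk is at most the cost of $x$. We show that such a walk hits a random group with probability at least $1/\beta$, and then we cover all groups greedily.

\subsection{Warm-up: testing a fractional solution against a function}

Fix a feasible solution $x$, and let $L=\sum_e c_ex_e$. For a function $\phi:V\to\RR$, define
$$ D(\phi)=\phi(r)+\sum_{e=\{u,v\}\in E}x_e\,|\phi(u)-\phi(v)|. $$
We use the feasibility of $x$ only through the following claim.

\begin{claim}
\label{cl:test}
For each $i$ there is a probability distribution $m_i$ supported on $S_i$ such that, for every $\phi:V\to\RR$,
$$ \sum_v m_i(v)\phi(v)\le D(\phi). $$
In particular, $\sum_v m_i(v)\,d(r,v)\le L$.
\end{claim}

\begin{proof}
Decompose a unit flow from $r$ to $S_i$ into paths. This gives a random path from $r$ to $S_i$ that uses each edge $e$ with probability at most $x_e$. Let $m_i$ be the distribution of its last vertex. The value of $\phi$ at that vertex is at most $\phi(r)$ plus the sum of $|\phi(u)-\phi(v)|$ over the edges of the path. Taking expectations proves the first inequality. For the second one, take $\phi(v)=d(r,v)$.
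\end{proof}

The bound $D(\phi)$ is the same for all groups. Applied to $\phi=p_{s,t}$, it limits how much the first $s$ steps of a walk can raise the chance of visiting any one group at time $t$. If the $X_t$ are independent, then $p_{s,t}\equiv1$, but the walk may be very long. If the walk never moves, it costs nothing, but $p_{s,t}$ is concentrated on one vertex. Theorem~\ref{thm:walk} interpolates between these two cases.

\subsection{The integrality gap}

We first hit a $1/\beta$ fraction of the groups, under arbitrary weights.

\begin{lemma}
\label{lem:partial}
Let $w_1,\ldots,w_k\ge0$ sum to $1$, and let $w(F)$ denote the total weight of the groups hit by $F$. There is a random rooted tree $F$ with $\E[c(F)]\le3L$ and $\E[w(F)]\ge1/\beta$.
\end{lemma}

If $L=0$, Claim~\ref{cl:test} shows that every group has a vertex at distance zero from $r$, and the lemma follows. So assume that $L>0$.

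\paragraph{The random tree.}
Choose $\epsilon\in(0,\frac12]$ with $\epsilon\max_v d(r,v)\le L$, and set
$$ \pi(v)=(1-\epsilon)\sum_i w_im_i(v)+\frac{\epsilon}{n},\qquad \lambda=\frac{T\ln n}{L}. $$
Let $X_1,\ldots,X_T$ be the walk given by Theorem~\ref{thm:walk}. Join $r$ to $X_1$, and each $X_{t-1}$ to $X_t$, by shortest paths. Let $F$ be a spanning tree of the union of these paths.

To count visits to the groups, define
$$ \rho_i(v)=\frac{m_i(v)}{\pi(v)},\qquad Y_i=\sum_{t=1}^T\rho_i(X_t). $$
Then $\E[Y_i]=T$, and $F$ hits $S_i$ whenever $Y_i>0$. By the choice of $\pi$,
\begin{equation}
\label{eq:avg}
\sum_i w_i\rho_i(v)\le2\qquad\text{for all } v\in V.
\end{equation}

\begin{claim}
\label{cl:cost}
$\E[c(F)]\le3L$.
\end{claim}

\begin{proof}
Claim~\ref{cl:test} and the choice of $\epsilon$ give $\E[d(r,X_1)]\le2L$. By (\ref{eq:length}), the remaining paths have expected total cost at most $L$.
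\end{proof}

\begin{claim}
\label{cl:diag}
For every $t$, we have $\sum_i w_i\,\E[\rho_i(X_t)^2]\le2T$.
\end{claim}

\begin{proof}
The sum equals $\sum_{i,v}w_i\rho_i(v)\,m_i(v)$. Since $m_i(v)\le1$, inequality (\ref{eq:avg}) bounds it by $2n$. Since $w_i\rho_i(v)\le2$, it is also at most $2\sum_{i,v}m_i(v)=2k$.
\end{proof}

\begin{claim}
\label{cl:cross}
$\sum_i w_i\sum_{s<t}\E[\rho_i(X_s)\rho_i(X_t)]\le T^2\left(1+4\sqrt{H_T}\,\ln n\right)$.
\end{claim}

\begin{proof}
Fix $s<t$. By the definition of $p_{s,t}$ and Claim~\ref{cl:test},
$$ \E[\rho_i(X_t)\mid X_{\le s}]=\sum_v m_i(v)\,p_{s,t}(v)\le D(p_{s,t}). $$
The right-hand side is nonnegative and does not depend on $i$. Multiplying by $w_i\rho_i(X_s)$, summing over $i$ and using (\ref{eq:avg}), we get
$$ \sum_i w_i\,\E[\rho_i(X_s)\rho_i(X_t)]\le2\,\E[D(p_{s,t})]. $$
Now recall that $\E[p_{s,t}(r)]=1$, and that $d(u,v)\le c_e$ for every edge $e=\{u,v\}$. Applying (\ref{eq:smooth}) to each $t$ and each edge gives
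$$ \sum_{s<t}\E[D(p_{s,t})]\le\frac{T^2}{2}+T\cdot2\lambda\sqrt{H_T}\sum_e x_ec_e
=\frac{T^2}{2}+2T^2\sqrt{H_T}\,\ln n. \qedhere $$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
The cost is bounded in Claim~\ref{cl:cost}. Choose an index $i$ according to $w$, independently of the walk, and let $Y=Y_i$. Then $\E[Y]=T$, and Claims~\ref{cl:diag} and~\ref{cl:cross} give
$$ \E[Y^2]\le2T^2+2T^2\left(1+4\sqrt{H_T}\,\ln n\right)=\beta T^2. $$
By Cauchy--Schwarz, $\E[w(F)]\ge\Pr[Y>0]\ge\E[Y]^2/\E[Y^2]\ge1/\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $j\ge1$ groups have not been hit yet. Apply Lemma~\ref{lem:partial} with weight $1/j$ on each of them and weight zero on the others. We have $\E[c(F)]\le3\beta L\,\E[w(F)]$ and $\E[w(F)]>0$. Since costs are nonnegative, some outcome satisfies $w(F)>0$ and $c(F)\le3\beta L\,w(F)$. If this tree hits $a\ge1$ of the $j$ groups, its cost is at most
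$$ 3\beta L\,\frac aj\le3\beta L\,(H_j-H_{j-a}). $$
Buy it, and repeat until every group is hit. The total cost is at most $3\beta LH_k$. All the trees contain $r$, so their union contains a group Steiner tree.
\end{proof}

\section{Walks that forget their past}
\label{sec:walks}

This section proves Theorem~\ref{thm:walk} and shows that it cannot be improved. We write $I(\cdot\,;\cdot)$ for mutual information, with natural logarithms.

\subsection{The construction}

Draw $X_1$ from $\pi$. Let $t\ge2$, and suppose that the law $P$ of $X_{\le t-1}$ has been defined and is positive on all of $V^{t-1}$. Among all joint laws $q$ of $(X_{\le t-1},X_t)$ with marginals $P$ and $\pi$, choose one that minimizes
\begin{equation}
\label{eq:objective}
J(q)=\lambda\,\E[d(X_{t-1},X_t)]+\sum_{s=1}^{t-1}I(X_{\le s};X_t).
\end{equation}
To write this explicitly, let $q_s$ be the law of $(X_{\le s},X_t)$ under $q$, and let $P_s$ be the law of $X_{\le s}$. Then
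\begin{equation}
\label{eq:info}
I(X_{\le s};X_t)=\sum_{\sigma\in V^s}\sum_{v\in V}q_s(\sigma,v)\ln\frac{q_s(\sigma,v)}{P_s(\sigma)\pi(v)}.
\end{equation}
Here $q_s$ is linear in $q$, and the denominators are fixed. So every term of $J$ is continuous and convex on the compact polytope of admissible laws, and a minimizer exists. The next lemma shows that the construction can be continued.

\begin{lemma}
\label{lem:positive}
Every minimizer $q$ is strictly positive on $V^{t-1}\times V$.
\end{lemma}

\begin{proof}
Suppose that $q$ has a zero entry. Let $\bar q=P\otimes\pi$, which is admissible and strictly positive, and let $q^\eta=(1-\eta)q+\eta\bar q$. Separating the term $s=t-1$, we can write
$$ J(q)=J_0(q)+\sum_{\omega,v}q(\omega,v)\ln q(\omega,v), $$
where $J_0$ is convex and finite. By convexity, $J_0(q^\eta)\le J_0(q)+O(\eta)$ as $\eta\to0$. Each positive entry of $q$ changes the sum by $O(\eta)$. Each zero entry $(\omega,v)$ changes it by $\bar q(\omega,v)\,\eta\ln\eta+O(\eta)$. Hence $J(q^\eta)<J(q)$ for small $\eta>0$, a contradiction.
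\end{proof}

The length bound follows by comparing each step with not moving.

\begin{lemma}
\label{lem:length}
The walk satisfies (\ref{eq:length}).
\end{lemma}

\begin{proof}
Let $\Phi_t=\sum_{s=1}^{t-1}I(X_{\le s};X_t)$, so that $\Phi_1=0$ and $\Phi_T\ge0$. The choice $X_t=X_{t-1}$ is admissible in (\ref{eq:objective}). Its value is
$$ \sum_{s=1}^{t-1}I(X_{\le s};X_{t-1})=\Phi_{t-1}+I(X_{\le t-1};X_{t-1}). $$
The last term is the entropy of $\pi$, which is at most $\ln n$. Therefore the minimizer satisfies
$$ \lambda\,\E[d(X_{t-1},X_t)]+\Phi_t\le\Phi_{t-1}+\ln n. $$
Sum this over $t=2,\ldots,T$.
\end{proof}

\subsection{Analysis of the conditional densities}

Fix $t\ge2$ and distinct points $u,v\in V$, and let $\Lambda=\lambda\,d(u,v)$. Our probability space is the set of histories $\omega\in V^{t-1}$, with the filtration generated by the prefixes $X_{\le s}$. Put
$$ a_s=p_{s,t}(u),\qquad b_s=p_{s,t}(v),\qquad \ell_s=\ln\frac{a_s}{b_s}\qquad(1\le s\le t-1), $$
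and $a_0=b_0=1$, $\ell_0=0$. By Lemma~\ref{lem:positive}, $(a_s)$ and $(b_s)$ are positive. They are martingales under $P$.

Let $P_u$ and $P_v$ be the laws of the history conditioned on $X_t=u$ and on $X_t=v$. By Bayes' rule, their densities with respect to $P$ on the first $s$ coordinates are $a_s$ and $b_s$. Both laws have full support. Let $Q=\frac12(P_u+P_v)$. We write $\E_u$, $\E_v$ and $\E_Q$ for expectations under these three laws, and $\E$ for expectations under $P$.

We start with the optimality condition for (\ref{eq:objective}).

\begin{lemma}
\label{lem:optimality}
There is a constant $\gamma$ such that $\gamma-\Lambda\le\sum_{s=1}^{t-1}\ell_s\le\gamma+\Lambda$ for every history.
\end{lemma}

\begin{proof}
By (\ref{eq:info}), the partial derivative of $J$ at the minimizer, with respect to the entry $q(\omega,z)$, is
$$ \lambda\,d(\omega_{t-1},z)+\sum_{s=1}^{t-1}\left(1+\ln p_{s,t}(z)\right), $$
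where $p_{s,t}$ is evaluated on the history $\omega$. Take two distinct histories $\omega,\omega'$. Add $\eta$ to $q(\omega,u)$ and $q(\omega',v)$, and subtract $\eta$ from $q(\omega,v)$ and $q(\omega',u)$. This preserves both marginals. By Lemma~\ref{lem:positive}, it is admissible for small $\eta$ of either sign, so the derivative of $J$ in this direction is zero. It follows that
$$ \sum_{s=1}^{t-1}\ell_s(\omega)+\lambda\left(d(\omega_{t-1},u)-d(\omega_{t-1},v)\right) $$
has the same value $\gamma$ for all $\omega$. By the triangle inequality, the second term lies in $[-\Lambda,\Lambda]$.
\end{proof}

Next we turn this bound on a sum into a bound on squared increments. An increment of $\ell$ at time $s$ contributes to $t-s$ terms of the sum, which explains the weights below.

\begin{lemma}
\label{lem:squares}
$\sum_{s=1}^{t-1}(t-s)^2\,\E_Q[(\ell_s-\ell_{s-1})^2]\le4\Lambda^2$.
\end{lemma}

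\begin{proof}
For $0\le s\le t-1$, define
$$ A_s=\sum_{j=1}^{s}(t-j)(\ell_j-\ell_{j-1}). $$
Summation by parts gives $A_{t-1}=\sum_{s=1}^{t-1}\ell_s$.

Under $P_u$, the ratio $b_s/a_s$ is a martingale. By Jensen's inequality, $\ell_s=-\ln(b_s/a_s)$ is a submartingale, and hence so is $A_s$. In the same way, $a_s/b_s$ is a martingale under $P_v$, and $A_s$ is a supermartingale under $P_v$. Together with Lemma~\ref{lem:optimality}, this gives
$$ \gamma-\Lambda\le\E_v[A_{t-1}\mid X_{\le s}]\le A_s\le\E_u[A_{t-1}\mid X_{\le s}]\le\gamma+\Lambda. $$
Since $P_u$ and $P_v$ have full support, these inequalities hold for every history and every $0\le s\le t-1$.

Thus $B_s=A_s-\gamma+\Lambda$ is a $P_u$-submartingale with values in $[0,2\Lambda]$. In particular $\E_u[B_{s-1}(B_s-B_{s-1})]\ge0$, and so
$$ \E_u[(A_s-A_{s-1})^2]\le\E_u[B_s^2]-\E_u[B_{s-1}^2]. $$
Summing over $s$ gives $\sum_s\E_u[(A_s-A_{s-1})^2]\le4\Lambda^2$. The same argument applies under $P_v$ to the submartingale $\gamma+\Lambda-A_s$. The lemma is the average of the two inequalities.
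\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
By Lemma~\ref{lem:length}, only (\ref{eq:smooth}) remains. It is trivial if $t=1$ or $u=v$, so we continue with the notation above. Let
$$ M_s=\frac{a_s-b_s}{a_s+b_s}=\tanh\frac{\ell_s}{2}. $$
On the first $s$ coordinates, $Q$ has density $(a_s+b_s)/2$ with respect to $P$. Since $a_s-b_s$ is a $P$-martingale, $M_s$ is a $Q$-martingale, with $M_0=0$. For the same reason,
$$ \E\,|a_s-b_s|=2\,\E_Q|M_s|. $$
Let $\theta_j=\E_Q[(M_j-M_{j-1})^2]$. The function $\tanh$ is $1$-Lipschitz, so Lemma~\ref{lem:squares} gives $\sum_j(t-j)^2\theta_j\le\Lambda^2$. Martingale increments are orthogonal, so $\E_Q[M_s^2]=\sum_{j\le s}\theta_j$. Hence
$$ \sum_{s=1}^{t-1}(t-s)\,\E_Q[M_s^2]=\sum_{j=1}^{t-1}\frac{(t-j)(t-j+1)}{2}\,\theta_j\le\Lambda^2. $$
Finally, by Cauchy--Schwarz,
$$ \sum_{s=1}^{t-1}\E\,|a_s-b_s|\le2\sum_{s=1}^{t-1}\sqrt{\E_Q[M_s^2]}
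\le2\left(\sum_{s=1}^{t-1}\frac1{t-s}\right)^{1/2}\Lambda\le2\Lambda\sqrt{H_T}. \qedhere $$
\end{proof}

\subsection{Optimality of the tradeoff}

Let $V=\{1,\ldots,n\}$ with $d(u,v)=|u-v|$, let $\pi$ be uniform, and let $T=n$. For $\lambda=\ln n$, Theorem~\ref{thm:walk} gives a walk of expected length at most $n$ for which
$$ R=\sum_{s<t}\ \sum_{v=1}^{n-1}\E\,|p_{s,t}(v+1)-p_{s,t}(v)| $$
is $O(n^2\log^{3/2}n)$. No walk of this length does better. This is a statement about Theorem~\ref{thm:walk} only, and it gives no lower bound on the integrality gap.

\begin{proposition}
In this setting, every walk with marginals $\pi$ and expected length at most $n$ has $R=\Omega(n^2\log^{3/2}n)$.
\end{proposition}

The reason is that a short walk on a line can be predicted by linear extrapolation. We use two standard tools from analysis: Lipschitz truncation, and a square-function estimate for second differences (cf.~\cite{Dor85}).

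\begin{proof}
Assume that $n$ is large. With probability at least $0.9$, the walk has length at most $10n$. Fix such an outcome.

Let $K=4000$, and call a time $t$ {\em bad} if $|X_t-X_{t'}|>K|t-t'|$ for some $t'$. For each bad $t$, take the real interval with endpoints $t$ and $t'$. A minimal subfamily with the same union covers every point at most twice. An interval $[a,b]$ in this subfamily contains at most $2(b-a)$ integers, and the walk travels more than $K(b-a)$ during it. So there are at most $40n/K=n/100$ bad times.

On the remaining times, $t\mapsto X_t$ is $K$-Lipschitz. Extend it to $f:\ZZ\to\RR$, linearly between consecutive remaining times and by constants outside them. The increments of $f$ are bounded by $K$, and at most $n$ of them are nonzero. Let
$$ \Delta_\tau(s)=f(s+\tau)-2f(s)+f(s-\tau). $$
This sequence is obtained from the increments of $f$ by a Fourier multiplier of modulus $2\sin^2(\tau\xi/2)/|\sin(\xi/2)|$. Splitting at $\tau=1/|\xi|$ shows that $\sum_{\tau\ge1}\tau^{-3}\sin^4(\tau\xi/2)=O(\xi^2)$. By Plancherel's theorem,
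\begin{equation}
\label{eq:second}
\sum_{\tau\ge1}\frac1{\tau^3}\sum_{s\in\ZZ}\Delta_\tau(s)^2=O(n).
\end{equation}

Choose an integer $s\in(n/3,2n/3]$ uniformly; there are at least $n/4$ choices. Independently, choose an integer $\tau\in[\sqrt n,n/3]$ with probability $1/(Z\tau)$, where $Z=\Theta(\log n)$ is the normalizing constant. The probability that one of $s-\tau$, $s$, $s+\tau$ is bad is at most $0.12$. By (\ref{eq:second}), the mean of $(\Delta_\tau(s)/\tau)^2$ is $O(1/Z)$. So for a suitable absolute constant $C$, we have $|\Delta_\tau(s)|\le C\tau/\sqrt Z$ except with probability $0.1$.

Now let the walk be random again. For fixed $s$ and $\tau$, let $\alpha_{s,\tau}$ be the probability that
$$ |X_{s+\tau}-(2X_s-X_{s-\tau})|\le C\tau/\sqrt Z. $$
We have shown that the mean of $\alpha_{s,\tau}$ over our choice of $s$ and $\tau$ is at least $0.9\cdot0.78>\frac12$. Thus $\sum_{s,\tau}\alpha_{s,\tau}/\tau\ge nZ/8$. The event above places $X_{s+\tau}$ in a set of $O(\tau/\sqrt Z)$ points that is determined by $X_{\le s}$. Therefore
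$$ \E\Big[\max_v p_{s,s+\tau}(v)\Big]=\Omega\big(n\sqrt Z\,\alpha_{s,\tau}/\tau\big). $$
The function $p_{s,t}$ has average $1$ over $V$, so $\sum_v|p_{s,t}(v+1)-p_{s,t}(v)|\ge\max_v p_{s,t}(v)-1$. Summing over the pairs $(s,\tau)$ gives $R\ge\Omega(n^2Z^{3/2})-n^2$.
\end{proof}

\section{Packing trees}
\label{sec:packing}

\paragraph{Fractional packings.}
Give the edges capacities $y_e\ge0$, and assume that no group contains the root. Let $\kappa$ be the minimum of $\sum_{e\in\delta(U)}y_e$ over all sets $U\subseteq V\setminus\{r\}$ that contain some group. A {\em fractional packing} assigns weights $z_F\ge0$ to rooted trees so that $\sum_{F\ni e}z_F\le y_e$ for every edge $e$. It {\em serves} $S_i$ at rate $\sum_{F\text{ hits }S_i}z_F$. No packing can serve all groups at a rate above $\kappa$.

\begin{theorem}
\label{thm:packing}
There is a fractional packing of group Steiner trees with total weight at least $\kappa/(3\beta H_k)$. There is also a fractional packing of rooted trees that serves every group at rate at least $\kappa/(3\beta)$.
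\end{theorem}

The proof uses the usual duality between packings and integrality gaps \cite{CV02,JMS03}.

\begin{proof}
We may assume that $\kappa>0$. Then $x=y/\kappa$ is feasible for (\ref{eq:lp}), whatever the costs are.

By LP duality, the largest total weight of a packing of group Steiner trees is the minimum of $\sum_e c_ey_e$ over all $c\ge0$ such that every group Steiner tree has cost at least $1$. For any such $c$, Theorem~\ref{thm:gap} gives $1\le3\beta H_k\sum_e c_ey_e/\kappa$. This proves the first statement.

Similarly, the largest rate at which all groups can be served is the minimum of $\sum_e c_ey_e$ over all $c\ge0$ and all probability vectors $w$ such that $c(F)\ge w(F)$ for every rooted tree $F$. For any such $c$ and $w$, the random tree of Lemma~\ref{lem:partial} satisfies
$$ \frac1\beta\le\E[w(F)]\le\E[c(F)]\le\frac3\kappa\sum_e c_ey_e. $$
This proves the second statement.
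\end{proof}

\begin{thebibliography}{HKKSW07}

\bibitem[arX26a]{arXiv26a}
Almost tight approximation algorithm for group Steiner tree.
\newblock arXiv:2612.22755, 2026.

\bibitem[arX26b]{arXiv26b}
Tight approximation bounds for group Steiner tree and directed Steiner tree.
\newblock arXiv:2612.22610, 2026.

\bibitem[Bar96]{Bar96}
Y. Bartal.
\newblock Probabilistic approximation of metric spaces and its algorithmic applications.
\newblock {\em Proc. of IEEE FOCS}, 184--193, 1996.

\bibitem[BN26]{BN26}
A. Belgi and Z. Nutov.
\newblock Group Steiner tree and directed submodular orienteering.
\newblock arXiv:2612.31745, 2026.

\bibitem[CV02]{CV02}
R. Carr and S. Vempala.
\newblock Randomized metarounding.
\newblock {\em Random Structures and Algorithms}, 20(3):343--352, 2002.

\bibitem[CCGG98]{CCGG98}
M. Charikar, C. Chekuri, A. Goel, and S. Guha.
\newblock Rounding via trees: Deterministic approximation algorithms for group Steiner trees and $k$-median.
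\newblock {\em Proc. of ACM STOC}, 114--123, 1998.

\bibitem[CP05]{CP05}
C. Chekuri and M. P\'al.
\newblock A recursive greedy algorithm for walks in directed graphs.
\newblock {\em Proc. of IEEE FOCS}, 245--253, 2005.

\bibitem[Dor85]{Dor85}
J. R. Dorronsoro.
\newblock A characterization of potential spaces.
\newblock {\em Proc. of the AMS}, 95(1):21--31, 1985.

\bibitem[FRT04]{FRT04}
J. Fakcharoenphol, S. Rao, and K. Talwar.
\newblock A tight bound on approximating arbitrary metrics by tree metrics.
\newblock {\em Journal of Computer and System Sciences}, 69(3):485--497, 2004.

\bibitem[GKR00]{GKR00}
N. Garg, G. Konjevod, and R. Ravi.
\newblock A polylogarithmic approximation algorithm for the group Steiner tree problem.
\newblock {\em Journal of Algorithms}, 37(1):66--84, 2000.

\bibitem[HKKSW07]{HKKSW07}
E. Halperin, G. Kortsarz, R. Krauthgamer, A. Srinivasan, and N. Wang.
\newblock Integrality ratio for group Steiner trees and directed Steiner trees.
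\newblock {\em SIAM Journal on Computing}, 36(5):1494--1511, 2007.

\bibitem[HK03]{HK03}
E. Halperin and R. Krauthgamer.
\newblock Polylogarithmic inapproximability.
\newblock {\em Proc. of ACM STOC}, 585--594, 2003.

\bibitem[JMS03]{JMS03}
K. Jain, M. Mahdian, and M. R. Salavatipour.
\newblock Packing Steiner trees.
\newblock {\em Proc. of ACM-SIAM SODA}, 266--274, 2003.

\bibitem[JKO98]{JKO98}
R. Jordan, D. Kinderlehrer, and F. Otto.
\newblock The variational formulation of the Fokker--Planck equation.
\newblock {\em SIAM Journal on Mathematical Analysis}, 29(1):1--17, 1998.

\bibitem[KLMN05]{KLMN05}
R. Krauthgamer, J. R. Lee, M. Mendel, and A. Naor.
\newblock Measured descent: A new embedding method for finite metrics.
\newblock {\em Geometric and Functional Analysis}, 15(4):839--858, 2005.

\bibitem[L\'eo14]{Leo14}
C. L\'eonard.
\newblock A survey of the Schr\"odinger problem and some of its connections with optimal transport.
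\newblock {\em Discrete and Continuous Dynamical Systems}, 34(4):1533--1574, 2014.

\bibitem[Rao99]{Rao99}
S. Rao.
\newblock Small distortion and volume preserving embeddings for planar and Euclidean metrics.
\newblock {\em Proc. of ACM SoCG}, 300--306, 1999.

\bibitem[RW89]{RW89}
G. Reich and P. Widmayer.
\newblock Beyond Steiner's problem: A VLSI oriented generalization.
\newblock {\em Proc. of WG}, 196--210, 1989.

\end{thebibliography}

\end{document}
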